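\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\E{\mathop{\mathbb E}\displaylimits}
\renewcommand\P{\mathop{\mathbb P}\displaylimits}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ex}{ex}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\bx{{\bf x}}
\def\bone{{\bf 1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}{\noindent {\sc Proof:}}{$\Box$ \medskip}

\title{\bf Is There an Average John Theorem for Edit Distance?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Label the vertices of a graph of spectral gap $\gamma$ with points of a metric space, and divide the average distance between two independent vertices by the average distance across an edge. For a $d$-dimensional norm, Naor's {\em average John theorem} says that the ratio is $O(\log d)/\gamma$.

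For edit distance on strings of length $d$, the Ostrovsky--Rabani embedding into $\ell_1$ gives the bound $2^{O(\sqrt{\log d\log\log d})}/\gamma$, and that embedding was recently shown to be essentially optimal. Does a polylogarithmic bound hold nonetheless?

We show that it does. Over every alphabet the ratio is $O(\log d\log\log d)/\gamma$, and already for binary strings it can be $\Omega(\log d)/\gamma$. Equivalently, edit distance embeds into squared Euclidean distance with average distortion $O(\log d\log\log d)$, which is optimal up to the $\log\log d$ factor.

We also obtain a Cheeger-type rounding of edit distance for every sparsest cut instance with rank-1 demands. A labeling by strings of cost $\epsilon\le 1/(\log d\log\log d)$ yields a cut of sparsity $O(\sqrt{\epsilon\log d\log\log d})$.
\end{abstract}

\section{Introduction}

The {\em edit distance} $\ed(x,y)$ is the least number of insertions, deletions and substitutions of symbols that turn the string $x$ into the string $y$. We describe a weighted undirected graph $G$ on a finite set $V$ by a symmetric probability distribution on $V\times V$, with self-loops allowed. If $\mu$ is the marginal of $G$, the {\em spectral gap} of $G$ is
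\[ \gamma(G):=\min_{f:V\to\R}\ \frac{\E_{(u,v)\sim G}\,(f(u)-f(v))^2}{\E_{u,v\sim\mu}\,(f(u)-f(v))^2}, \]
where $u,v\sim\mu$ are independent and the minimum is over $f$ with nonzero denominator. Let $\kappa(d)$ be the least number such that
\begin{equation}\label{eq:kappa}
\gamma(G)\cdot\E_{u,v\sim\mu}\ed(x_u,x_v)\ \le\ \kappa(d)\cdot\E_{(u,v)\sim G}\ed(x_u,x_v)
\end{equation}
for every graph $G$, every alphabet, and all strings $x_v$ of length at most $d$.

An inequality of this kind is called a {\em nonlinear spectral gap} inequality. By duality, its best constant is the {\em average distortion} with which the metric embeds into squared Euclidean distance \cite{Rab08,Nao14}. Andoni, Naor, Nikolov, Razenshteyn and Waingarten \cite{ANN18} showed that such inequalities yield data-dependent partitions of the metric space; see also \cite{KNT21}.

For $\ell_1$ the best constant is 1, since an $\ell_1$ metric is a nonnegative combination of cuts. For an arbitrary $d$-dimensional norm it is $O(\log d)$, by Naor's average John theorem \cite{Nao21}, even though embedding the norm into $\ell_1$ can require distortion polynomial in $d$. Jayaram, Waingarten and Zhang \cite{JWZ24} proved a nearly logarithmic bound for the related problem of data-dependent hashing of the Earth Mover's distance.

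For edit distance, the best upper bound that we know in the literature is
\[ \kappa(d)\le 2^{O(\sqrt{\log d\log\log d})}, \]
which follows from the embedding into $\ell_1$ of Ostrovsky and Rabani \cite{OR07}. A recent preprint \cite{Ope26} establishes this distortion bound uniformly in the alphabet and shows that it is tight up to the constant in the exponent. A better embedding into $\ell_1$ therefore cannot bring $\kappa(d)$ down much further. The earlier lower bounds \cite{KN06,KR09,AK10}, whose far pairs are independent as in \eqref{eq:kappa}, are much smaller. They reach $\Omega(\log d)$ for $\ell_1$ and $\Omega(\log d/\log\log d)$ for squared Euclidean distance.

Trevisan \cite{Tre13} got around a similar obstruction for the sparsest cut problem. He showed that a solution of cost $\epsilon$ of the Goemans--Linial relaxation cannot in general be rounded to a cut of sparsity $O(\sqrt\epsilon)$, but that this {\em Cheeger-type} rounding is possible when the demand matrix has rank one. With such demands, either half of the measure lies in a small ball, and the distance to that ball is a good embedding, or a constant fraction of the pairs are far apart, and an estimate at a single scale is enough. The pairs on the left of \eqref{eq:kappa} form a rank-1 demand matrix. This suggests our question: {\em do rank-1 demands also escape the obstruction for edit distance, so that $\kappa(d)$ is polylogarithmic?}

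\paragraph{Negative Result.} We show that $\kappa(d)=\Omega(\log d)$, using binary strings and a graph of constant spectral gap (Theorem \ref{th:lower}). As in \cite{KN06,KR09,AK10}, an edge of the graph combines a shift with noise.

\paragraph{Positive Results.} Our main result, Theorem \ref{th:main}, is that
\[ \kappa(d)=O(\log d\,\log\log d). \]
This determines $\kappa(d)$ within a factor $O(\log\log d)$. We do not know whether that factor is needed.

It follows that embedding an $n$-vertex bounded-degree expander into strings of length $d$ requires distortion $\Omega(\log n/(\log d\log\log d))$. It also follows, by Cheeger's inequality, that if all edges of a graph of conductance $\epsilon$ join strings at distance at most $k$, then a ball of radius $O(k\log d\log\log d/\epsilon^2)$ contains half of the measure. In the terminology of \cite{ANN18}, the {\em cutting modulus} of edit distance is $O(\log d\log\log d/\epsilon^2)$. In Section \ref{sec:round} we derive the embedding of small average distortion, a Cheeger-type rounding for arbitrary rank-1 demands, and balanced random partitions.

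We follow Trevisan's division into a concentrated and a spread case, both for Theorem \ref{th:main} and for the rounding. The main new work is in the spread case of Theorem \ref{th:main}. Composing optimal alignments along a random walk in $G$ gives a cheap alignment of the two endpoints. The walk is too short for its endpoints to be independent, but its transition matrix is close in operator norm to the rank-1 demand matrix. We deduce that, for each edge of the alignment grid, the matrix recording the use of that edge is close to a matrix of low rank. For independent $u$ and $v$, the $(u,v)$ entries of these low-rank matrices form an almost exact flow in the grid. The flow may have negative values, so we must bound its cost in absolute value. We do so by showing that every $O(\log d/\gamma)$ further steps of the walk replace the loss by its square root.

The bound on the rank adapts ideas used for unique games on expanders \cite{AKK08,Kol11}. Replacing a part of a sparse pseudorandom object by a dense one is the theme of the dense model theorem \cite{GT08,RTTV08}. The usual form of that theorem needs pseudorandomness exponentially stronger than the desired accuracy, which here would require walks of length polynomial in $d$.

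\section{Matrices and Random Walks}

We write $t_+:=\max\{t,0\}$, and $\log$ is in base 2.

\subsection*{Norms}

Let $\Omega$ be a finite probability space in which every point has positive measure, and let $\|f\|:=(\E f^2)^{1/2}$. A matrix $M$ indexed by $\Omega$ acts by $Mf(u)=\sum_vM(u,v)f(v)$. Its operator norm $\|M\|$ and its singular values refer to this norm on functions. We measure row $u$ of $M$ in two ways:
\[ |M|_1(u):=\sum_v|M(u,v)|=\max_{|g|\le1}|Mg(u)|,\qquad |M|_2(u):=\max_{\|g\|\le1}|Mg(u)|. \]
Here $|g|\le 1$ is meant pointwise, so $|M|_1\le|M|_2$. Put $\mass(M):=\E|M|_1$. Expanding in an orthonormal basis shows that $\E|M|_2^2$ is the sum of the squares of the singular values. Hence
\begin{equation}\label{eq:mass}
\mass(M)^2\ \le\ \E|M|_2^2\ \le\ \rank(M)\cdot\|M\|^2 .
\end{equation}

A nonnegative matrix $B$ is {\em $K$-bounded} if its row sums are at most 1 and $\E[Bf]\le K\,\E[f]$ for all $f\ge0$. For such a matrix, Cauchy--Schwarz gives $(Bf)^2\le B(f^2)$ pointwise, and so $\|B\|\le\sqrt K$.

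\subsection*{Events of Small Width}

Let $G$ have gap $\gamma>0$ and marginal $\mu$, and discard the vertices of measure zero. Let $X_0,\ldots,X_N$ be the lazy random walk with $X_0\sim\mu$. Its transition matrix is $A(u,v)=\frac12 1_{u=v}+\frac12G(u,v)/\mu(u)$. Let $J$ be the rank-1 matrix $J(u,v):=\mu(v)$. Then
\begin{equation}\label{eq:mix}
\|A^t-J\|\le(1-\gamma/2)^t\le e^{-\gamma t/2}.
\end{equation}

Consider an automaton with states $[w]=\{1,\ldots,w\}$ that starts in state 1. At step $t$ it moves to a state determined by $t$, its current state, and the pair $(X_{t-1},X_t)$. An event $\cal E$ has {\em width $w$} if it is the event that such an automaton ends in a prescribed set of accepting states. We associate with $\cal E$ the matrix
\[ P_{\cal E}(u,v):=\P[\,{\cal E}\mbox{ and }X_N=v\mid X_0=u\,], \]
whose mass is $\P[{\cal E}]$.

\subsection*{Lifts}

Give $V\times[w]$ the product of $\mu$ and the uniform measure. A {\em lift} of $A^t$ is a nonnegative matrix $B$ on this space such that
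\[ \sum_{q\in[w]}B((u,p),(v,q))\le A^t(u,v)\qquad\mbox{for all }u,v,p. \]
An example is the joint transition matrix of the walk and an automaton over $t$ consecutive steps. The product of a lift of $A^t$ and a lift of $A^{t'}$ is a lift of $A^{t+t'}$. Since $\mu$ is stationary, every lift is $w$-bounded.

\section{The Spectral Inequality}

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that $\kappa(d)\le C\log d\log\log d$ for every $d\ge4$.
\end{theorem}

\subsection{Technical Preliminaries}

The following dichotomy goes back to Leighton and Rao \cite{LR99}. The form for product distributions is the one used in \cite{Tre13}.

\begin{lemma}\label{lm:dic}
Let $\rho$ be a semimetric on $V$, let $\mu$ be a distribution on $V$, and let $t\ge0$. Either some ball $\{v:\rho(z,v)\le t\}$ has measure at least $1/2$, or $\P_{u,v\sim\mu}[\rho(u,v)>t]\ge1/2$.
\end{lemma}

\begin{proof}
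If there is no such ball, the last inequality holds conditionally on each $u$.
\end{proof}

Next we show that a matrix dominated by an almost rank-1 matrix has few large singular values. The normalized tensor square in the proof is a device from \cite{AKK08}.

\begin{lemma}\label{lm:rank}
Let $P$ be a power of $A$ with $\|P-J\|\le\lambda$, and let $0\le B\le P$ entrywise. For every integer $m\ge1$ there is a matrix $L$ of rank less than $m$ with $\|B-L\|^2\le m^{-1/2}+\lambda$.
\end{lemma}

\begin{proof}
We may assume $m\le|V|$, and we must bound the $m$-th singular value $\sigma$ of $B$. Let the coordinates of $f,g:V\to\R^m$ be the top $m$ left and right singular functions. Write $|\cdot|$ for Euclidean length, so that $\E|f|^2=\E|g|^2=m$. Write $\E_P$ for the expectation over pairs with law $\mu(u)P(u,v)$, and likewise $\E_J$. Define
\[ \psi(u,v):=\frac{\langle f(u),g(v)\rangle^2}{|f(u)|\,|g(v)|}=\left\langle\frac{f(u)\otimes f(u)}{|f(u)|},\frac{g(v)\otimes g(v)}{|g(v)|}\right\rangle, \]
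with $0/0=0$. Since $0\le B\le P$,
\[ m\sigma\le\E_P|\langle f(u),g(v)\rangle|\le\Big(\E_P|f(u)||g(v)|\Big)^{1/2}\Big(\E_P\psi\Big)^{1/2}\le\Big(m\,\E_P\psi\Big)^{1/2}. \]
The two tensors in the definition of $\psi$ have mean squared length $m$. Applying $\|P-J\|\le\lambda$ to each coordinate and then Cauchy--Schwarz, we get $\E_P\psi\le\E_J\psi+\lambda m$. By orthonormality $\E_J\langle f(u),g(v)\rangle^2=m$. As $\psi\le|\langle f(u),g(v)\rangle|$, this gives $\E_J\psi\le\sqrt m$. Altogether $m^2\sigma^2\le m(\sqrt m+\lambda m)$.
\end{proof}

For the rest of the section, $w\ge225$ is an integer and
\begin{equation}\label{eq:par}
K:=w^{15},\qquad s:=\left\lceil\frac{12\ln w}{\gamma}\right\rceil,\qquad r:=1+\lceil\log\log (K^4)\rceil,\qquad N:=225\,rs.
\end{equation}
Thus $\|A^s-J\|\le w^{-6}$. Since $\gamma\le2$, we have $N=O(\log w\log\log w/\gamma)$.

When lifts are multiplied, the ranks of their approximations add while the errors multiply. This makes the error much smaller than the inverse of the rank.

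\begin{lemma}\label{lm:block}
If $B$ is a product of $225$ lifts of $A^s$, then there is a matrix $L$ of rank at most $K$ with $\|B-L\|\le K^{-15}$.
\end{lemma}

\begin{proof}
A lift of $A^s$ consists of $w^2$ blocks, each entrywise between 0 and $A^s$. Apply Lemma \ref{lm:rank} to every block, with $m=w^{12}$ and $\lambda=w^{-6}$. This writes the $i$-th lift as $L_i+E_i$, where $\rank(L_i)\le w^{14}$ and $\|E_i\|\le w\cdot\sqrt2\,w^{-3}\le1/w$.

Take $L:=B-E_1\cdots E_{225}$. By telescoping, $L$ is a sum of 225 products, the $i$-th of which has $L_i$ as a factor. So $\rank(L)\le225w^{14}\le K$, and $\|B-L\|\le w^{-225}=K^{-15}$.
\end{proof}

\subsection{Low-Rank Approximations of Small Mass}

The rows of the matrix $B$ in Lemma \ref{lm:block} sum to at most 1. The matrix $L$ can have negative entries, and \eqref{eq:mass} bounds its rows only by a power of $w$. The next lemma shows that one more factor takes the square root of this bound. To allow for exceptional rows, we define the {\em excess}
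\[ \ex_a(M):=\E\,(|M|_1-a)_+ . \]

\begin{lemma}\label{lm:square}
Let $B,B'$ be $K$-bounded. Let $L,L'$ have rank at most $K$, with $\|B-L\|\le K^{-13}$ and $\|B'-L'\|\le K^{-13}$. Then for every $a\ge1$,
\[ \ex_a(L)\le4K^2/a\qquad\mbox{and}\qquad \ex_{\sqrt a}(BL')\le\ex_a(L)+6K^{-2}. \]
\end{lemma}

\begin{proof}
Both $L$ and $L'$ have norm at most $2\sqrt K$. By \eqref{eq:mass},
\begin{equation}\label{eq:rows}
\E|L|_2^2\le4K^2,\qquad\E|L'|_2^2\le4K^2.
\end{equation}
The first claim follows, because $(t-a)_+\le t^2/a$ for $t\ge 0$.

For the second claim, let $U:=\{v:|L'|_2(v)\le K^5\}$ and $e_1:=B(1_{U^c}\cdot|L'|_2)$. Since $B$ is $K$-bounded, \eqref{eq:rows} gives
\[ \E e_1\le K\cdot4K^2/K^5=4K^{-2}. \]
The functions $1_U\cdot L'g$ form a space of dimension at most $K$. Let $\Pi$ be the orthogonal projection onto the span of their pairwise products, so that $\rank(\Pi)\le K^2$.

Now take any $g$ with $|g|\le1$, and put $h:=1_U\cdot L'g$. Pointwise,
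\[ |h|\le K^5,\qquad |BL'g|\le|Bh|+e_1 . \]
Because $|B'g|\le1$, we have $(|h|-1)_+\le|(B'-L')g|$. Multiplying by $|h|+1\le 2K^5$ gives $\|(h^2-1)_+\|\le2K^{-8}$. Also $\Pi (h^2)=h^2$ and $\|h^2\|\le K^{10}$. Therefore, pointwise,
\begin{align*}
(Bh)^2\le B(h^2)&=L(\min\{h^2,1\})+L((h^2-1)_+)+(B-L)\Pi (h^2)\\
&\le|L|_1+e_2,
\end{align*}
where $e_2:=2K^{-8}|L|_2+K^{10}\,|(B-L)\Pi|_2$. By \eqref{eq:mass} and \eqref{eq:rows},
\[ \E e_2\le4K^{-7}+K^{10}\cdot K\cdot K^{-13}\le2K^{-2}. \]

Neither $e_1$ nor $e_2$ depends on $g$. We may thus maximize over $g$ separately in each row, and obtain
\[ |BL'|_1\le\sqrt{|L|_1+e_2}+e_1\le\sqrt a+(|L|_1-a)_++e_2+e_1 . \]
The last step uses $\sqrt{a+t}\le\sqrt a+t$ for $a\ge1$ and $t\ge0$. Subtract $\sqrt a$, take positive parts, and average.
\end{proof}

Taking square roots $O(\log\log w)$ times brings a power of $w$ down to 2. We want the resulting bound to be relative to the probability of an event, which may be small, so we first rescale the matrices.

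\begin{lemma}\label{lm:model}
For every event $\cal E$ of width $w$ of the walk $X_0,\ldots,X_N$, there is a matrix $Q_{\cal E}$ indexed by $V$ such that
\[ \rank(Q_{\cal E})\le w^{15},\qquad\|P_{\cal E}-Q_{\cal E}\|\le w^{-200},\qquad\mass(Q_{\cal E})\le2\,\P[{\cal E}]+w^{-9}. \]
\end{lemma}

\begin{proof}
Cut the walk into $r$ intervals of $225s$ steps. Let $B_j$ be the joint transition matrix of the walk and the automaton over the $j$-th interval. In $B_r$, set to zero the columns of the rejecting states. Each $B_j$ is a product of 225 lifts of $A^s$. Let $L_j$ be its approximation from Lemma \ref{lm:block}. Put $B:=B_1\cdots B_r$ and $L:=B_1\cdots B_{r-1}L_r$. Then
\[ P_{\cal E}(u,v)=\sum_qB((u,1),(v,q)),\qquad\mbox{and we define}\qquad Q_{\cal E}(u,v):=\sum_qL((u,1),(v,q)). \]
The rank of $Q_{\cal E}$ is at most $K$. Extending a function from $V$ to $V\times[w]$ is an isometry, and restricting a function to state 1 has norm $\sqrt w$. Hence
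\[ \|P_{\cal E}-Q_{\cal E}\|\le\sqrt w\,\|B-L\|\le wK^{-15}\le w^{-200}. \]

It remains to bound the mass. For $0\le j\le r$ let
\[ c_j:=B_{j+1}\cdots B_r\bone+w^{-10}\bone, \]
and let $C_j$ be the diagonal matrix with diagonal $c_j$. We have $w^{-10}\le c_j\le2$ and $B_jc_j\le c_{j-1}$. Define
\[ \hat B_j:=C_{j-1}^{-1}B_jC_j,\qquad\hat L_j:=C_{j-1}^{-1}L_jC_j,\qquad M_j:=\hat B_1\cdots\hat B_{j-1}\hat L_j . \]
The row sums of $\hat B_j$ are at most 1. A product of consecutive matrices $\hat B_j$ is entrywise at most $2w^{10}$ times a lift, so it is $K$-bounded. Moreover,
\[ \|\hat B_j-\hat L_j\|\le2w^{10}K^{-15}\le K^{-14},\qquad\|\hat B_1\cdots\hat B_j-M_j\|\le\sqrt K\cdot K^{-14}\le K^{-13}. \]
So for $1\le j<r$, Lemma \ref{lm:square} applies to the matrices $\hat B_1\cdots\hat B_j$ and $\hat B_{j+1}$, with approximations $M_j$ and $\hat L_{j+1}$. It gives
\[ \ex_{K^4}(M_1)\le4K^{-2},\qquad\ex_{\sqrt a}(M_{j+1})\le\ex_a(M_j)+6K^{-2}\quad(a\ge1). \]
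By the choice of $r$, we conclude that $\ex_2(M_r)\le6rK^{-2}$.

Finally, $L=C_0M_rC_r^{-1}$ and $c_r\ge1$, so
\[ |L|_1\le c_0\,|M_r|_1\le2c_0+2(|M_r|_1-2)_+ . \]
Average this over the rows $(u,1)$ with $u\sim\mu$. These rows have total measure $1/w$, and the average of $c_0$ on them is $\P[{\cal E}]+w^{-10}$. Thus
\[ \mass(Q_{\cal E})\le2\,\P[{\cal E}]+2w^{-10}+12rwK^{-2}\le2\,\P[{\cal E}]+w^{-9}. \]
\end{proof}

\subsection{Proof of Theorem \protect\ref{th:main}}

We first prove the inequality with an additive error, which is harmless when the strings are spread out.

\begin{lemma}\label{lm:flow}
Suppose that every $x_v$ has length exactly $d$. Let $N$ be given by \eqref{eq:par} with $w:=225(d+1)^2$. Then
\[ \E_{u,v\sim\mu}\ed(x_u,x_v)\le4N\E_{(u,v)\sim G}\ed(x_u,x_v)+\frac14 . \]
\end{lemma}

\begin{proof}
The {\em grid} has the points $\{0,\ldots,d\}^2$. Its horizontal, vertical and diagonal edges enter $(i,j)$ from $(i-1,j)$, $(i,j-1)$ and $(i-1,j-1)$, respectively. It has at most $w$ points and at most $w$ edges.

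\medskip\noindent{\em A path for every walk.}
For each pair $(u,v)$ fix a longest common subsequence of $x_u$ and $x_v$. View it as a strictly increasing partial map $\pi_{uv}$ from $[d]$ to $[d]$, with $x_u[i]=x_v[\pi_{uv}(i)]$. It is undefined at no more than $\ed(x_u,x_v)$ positions. Extend it to a nondecreasing map on $\{0,\ldots,d\}$ by
\[ \phi_{uv}(i):=\max\big(\{0\}\cup\{\pi_{uv}(i'):i'\le i,\ \pi_{uv}(i')\mbox{ is defined}\}\big). \]
Let $\pi$ and $\phi$ be the compositions of these maps along $X_0,\ldots,X_N$. The map $\phi$ is nondecreasing and $\phi(0)=0$. If $\pi(i)$ is defined, then induction along the walk gives
\[ \phi(i-1)<\phi(i)=\pi(i),\qquad x_{X_0}[i]=x_{X_N}[\pi(i)]. \]
By injectivity, $\pi$ is undefined at no more than $\sum_t\ed(x_{X_{t-1}},x_{X_t})$ positions.

We draw a path from $(0,0)$ to $(d,d)$ through the points $(i,\phi(i))$. From $(i-1,\phi(i-1))$ it goes vertically as far as needed. It then enters $(i,\phi(i))$ diagonally if $\pi(i)$ is defined, and horizontally otherwise. It finishes by going vertically from $(d,\phi(d))$ to $(d,d)$. The path has one horizontal edge for each position where $\pi$ is undefined, and equally many vertical edges. If ${\cal E}_e$ is the event that it uses the edge $e$, then
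\begin{equation}\label{eq:cost}
\sum_{e\ {\rm not\ diagonal}}\P[{\cal E}_e]\le2N\E_{(u,v)\sim G}\ed(x_u,x_v).
\end{equation}

Each ${\cal E}_e$ has width $w$. Indeed, the edges of the path with tail in column $i-1$ are determined by $\phi(i-1)$, $\phi(i)$, and whether $\pi(i)$ is defined. An automaton with $2(d+1)^2$ states can follow these three items along the walk. The edges with tail in column $d$ are determined by $\phi(d)$. Write $P_e$ for $P_{{\cal E}_e}$, and let $Q_e$ be the matrix supplied by Lemma \ref{lm:model}.

\medskip\noindent{\em The $Q_e$ almost form a flow.}
Let $b(z)$ be $1$ at $(d,d)$, $-1$ at $(0,0)$, and 0 at the other grid points. Every path is a unit flow, so for each grid point $z$,
\[ \sum_{e\ {\rm into}\ z}P_e-\sum_{e\ {\rm out\ of}\ z}P_e=b(z)A^N . \]
By \eqref{eq:mix}, $\|A^N-J\|\le w^{-200}$. Since $J$ has rank one, the matrix
\[ R_z:=\sum_{e\ {\rm into}\ z}Q_e-\sum_{e\ {\rm out\ of}\ z}Q_e-b(z)J \]
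has rank at most $7w^{15}$ and norm at most $7w^{-200}$. By \eqref{eq:mass}, $\mass(R_z)\le w^{-190}$.

\medskip\noindent{\em The flow almost avoids mismatches.}
Let $e$ be the diagonal edge into $(i,j)$. Let $Q'_e$ agree with $Q_e$ on the pairs $(u,v)$ with $x_u[i]\ne x_v[j]$, and vanish elsewhere. Give each symbol an independent uniform sign $\chi(\cdot)$, and let $S,S'$ be the diagonal matrices with entries $\chi(x_u[i])$ and $\chi(x_v[j])$.

The matrix $P_e$ is supported on pairs with $x_u[i]=x_v[j]$, so $SP_eS'=P_e$. Hence $Q_e-SQ_eS'$ has rank at most $2w^{15}$ and norm at most $2w^{-200}$, and its mass is at most $w^{-190}$. Its expectation over the signs is $Q'_e$. By convexity, $\mass(Q'_e)\le w^{-190}$.

\medskip\noindent{\em A signed flow bounds edit distance.}
Let $D_{uv}(i,j)$ be the edit distance between the first $i$ symbols of $x_u$ and the first $j$ symbols of $x_v$. Let $\nabla_eD_{uv}$ be its value at the head of $e$ minus its value at the tail. By the triangle inequality, $|\nabla_eD_{uv}|\le1$ on horizontal and vertical edges, and $|\nabla_eD_{uv}|\le2$ on diagonal edges. If $x_u[i]=x_v[j]$, the usual recurrence gives
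\[ D_{uv}(i,j)=\min\{D_{uv}(i-1,j-1),\ D_{uv}(i-1,j)+1,\ D_{uv}(i,j-1)+1\}. \]
The first term attains the minimum, so $\nabla_eD_{uv}=0$ on the diagonal edge into $(i,j)$.

Multiply the definition of $R_z(u,v)$ by $D_{uv}(z)$ and sum over $z$. This gives
\[ \mu(v)\ed(x_u,x_v)=\sum_eQ_e(u,v)\,\nabla_eD_{uv}-\sum_zR_z(u,v)\,D_{uv}(z). \]
Now multiply by $\mu(u)$, sum over $u$ and $v$, and use $D_{uv}\le d$:
\[ \E_{u,v\sim\mu}\ed(x_u,x_v)\le\sum_{e\ {\rm not\ diagonal}}\mass(Q_e)+2\sum_{e\ {\rm diagonal}}\mass(Q'_e)+d\sum_z\mass(R_z). \]
By Lemma \ref{lm:model} and \eqref{eq:cost}, the right side is at most
\[ 4N\E_{(u,v)\sim G}\ed(x_u,x_v)+w^{-8}+2w^{-189}+w^{-188}, \]
and the last three terms add up to less than $1/4$.
\end{proof}

In the concentrated case, a Fr\'echet embedding, that is, the distance to a fixed set, loses only a constant factor.

\begin{lemma}\label{lm:frechet}
If some string $z$ satisfies $\mu\{v:x_v=z\}\ge1/2$, then
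\[ \gamma\cdot\E_{u,v\sim\mu}\ed(x_u,x_v)\le2\E_{(u,v)\sim G}\ed(x_u,x_v). \]
\end{lemma}

\begin{proof}
Let $f(v):=\sqrt{\ed(x_v,z)}$. By the triangle inequality,
\[ (f(u)-f(v))^2\le|f(u)^2-f(v)^2|\le\ed(x_u,x_v)\le f(u)^2+f(v)^2 . \]
Since $f$ vanishes on half of the measure, $\E_{u,v\sim\mu}(f(u)-f(v))^2\ge\E f^2$. Therefore
\[ \gamma\E_{u,v\sim\mu}\ed(x_u,x_v)\le2\gamma\,\E f^2\le2\E_{(u,v)\sim G}(f(u)-f(v))^2\le2\E_{(u,v)\sim G}\ed(x_u,x_v). \]
\end{proof}

\begin{proof}[Of Theorem \ref{th:main}]
We may assume $\gamma>0$. Pad every string to length $d$ with a new symbol. No distance decreases, since erasing the new symbol turns an edit into at most one edit. No distance more than doubles, since the lengths of $x$ and $y$ differ by at most $\ed(x,y)$. So it suffices to treat strings of length exactly $d$.

Apply Lemma \ref{lm:dic} to the semimetric $\ed(x_u,x_v)$ with $t=0$. In the first case, Lemma \ref{lm:frechet} proves \eqref{eq:kappa} with the constant 2. In the second case $\E_{u,v\sim\mu}\ed(x_u,x_v)\ge1/2$, so the additive term in Lemma \ref{lm:flow} is at most half of the left side. Then \eqref{eq:kappa} holds with the constant $8N\gamma=O(\log d\log\log d)$.
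\end{proof}

\section{Rounding for Rank-1 Demands}\label{sec:round}

From now on the distribution $\mu$ need not be the marginal of $G$. The {\em sparsity} of a set $S$ with $0<\mu(S)<1$ is
\[ \frac{\E_{(u,v)\sim G}|1_S(u)-1_S(v)|}{\E_{u,v\sim\mu}|1_S(u)-1_S(v)|}. \]
We merge vertices with equal labels and identify each vertex with its string. We abbreviate $\kappa:=\kappa(d)=O(\log d\log\log d)$.

\begin{theorem}\label{th:round}
Let $V$ be a finite set of strings of length at most $d$, and let $\mu$ be a distribution on $V$ with $\Delta:=\E_{u,v\sim\mu}\ed(u,v)>0$.
\begin{enumerate}
\item There are vectors $\{\bx_v\}_{v\in V}$ such that $\E_{u,v\sim\mu}\|\bx_u-\bx_v\|_2^2=1$ and $\|\bx_u-\bx_v\|_2^2\le\kappa\ed(u,v)/\Delta$ for all $u,v\in V$.
\item For every graph $G$ on $V$ with $\E_{(u,v)\sim G}\ed(u,v)\le\epsilon\Delta$, a cut of sparsity $O(\sqrt{\kappa\epsilon}+\kappa\epsilon)$ exists and can be found in randomized polynomial time.
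\end{enumerate}
\end{theorem}

The first part is the duality argument of \cite{Nao14}. The second is the rounding of \cite{Tre13}. Our squared distances need not satisfy the triangle inequality, so in the concentrated case we use the edit distance that dominates them.

\medskip
\begin{proof}
For the first part we may assume that $\mu$ has full support, since the general case follows by taking a limit. The matrices of squared Euclidean distances with $\E_{u,v\sim\mu}\|\bx_u-\bx_v\|_2^2=1$ then form a compact convex set. Let $\alpha>0$ be the minimum on this set of $\max_{u\ne v}\|\bx_u-\bx_v\|_2^2/\ed(u,v)$. By the minimax theorem there are symmetric weights $W(u,v)\ge0$ such that $\sum_{u,v}W(u,v)\ed(u,v)=1$ and, for all $f:V\to\R$,
\[ \sum_{u,v}W(u,v)(f(u)-f(v))^2\ge\alpha\E_{u,v\sim\mu}(f(u)-f(v))^2 . \]
For small $\eta>0$ we can add self-loops to $\eta W$ to obtain a graph with marginal $\mu$. Its gap is at least $\eta\alpha$, and its average edge length is $\eta$. So \eqref{eq:kappa} gives $\alpha\le\kappa/\Delta$.

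For the second part, such vectors can be computed, up to a constant factor, by semidefinite programming. We use two standard facts, stated in \cite{Tre13}. Any map $F$ of $V$ into $\ell_1$ yields in polynomial time a cut of sparsity at most
\[ \frac{\E_{(u,v)\sim G}\|F(u)-F(v)\|_1}{\E_{u,v\sim\mu}\|F(u)-F(v)\|_1}. \]
Also, a finite Euclidean metric can be embedded into $\ell_1$ with distortion 2 in randomized polynomial time. Apply Lemma \ref{lm:dic} to $\|\bx_u-\bx_v\|_2$ with $t=1/4$.

Suppose that $U:=\{v:\|\bx_v-\bx_z\|_2\le1/4\}$ has measure at least $1/2$ for some $z$. Let $F(v):=(\kappa/\Delta)\min_{u\in U}\ed(u,v)$. Then $\|\bx_v-\bx_z\|_2\le\sqrt{F(v)}+1/4$, so
\[ 1=\E_{u,v\sim\mu}\|\bx_u-\bx_v\|_2^2\le2\E_{v\sim\mu}\|\bx_v-\bx_z\|_2^2\le4\,\E F+\frac14 . \]
As $F$ vanishes on $U$, we get $\E_{u,v\sim\mu}|F(u)-F(v)|\ge2\mu(U)\E F\ge3/16$. We also have $\E_{(u,v)\sim G}|F(u)-F(v)|\le\kappa\epsilon$. This gives a cut of sparsity at most $16\kappa\epsilon/3$.

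Otherwise $\E_{u,v\sim\mu}\|\bx_u-\bx_v\|_2\ge1/8$, while $\E_{(u,v)\sim G}\|\bx_u-\bx_v\|_2\le\sqrt{\kappa\epsilon}$ by Cauchy--Schwarz. Embedding the vectors into $\ell_1$ gives a cut of sparsity at most $16\sqrt{\kappa\epsilon}$.
\end{proof}

\subsection{An Extension to Balanced Partitions}

Because $G$ is arbitrary in Theorem \ref{th:round}, we can protect all close pairs at once, including pairs outside the support of $\mu$.

\begin{theorem}\label{th:part}
Let $V$ be a finite set of strings of length at most $d$, let $R>0$, and let $\mu$ be a distribution on $V$ under which every ball of radius $R$ centered in $V$ has measure at most $1/2$. For every $0\le k\le R/\kappa$ there is a random set $U\subseteq V$, always satisfying $1/4\le\mu(U)\le3/4$, that separates each pair at distance at most $k$ with probability $O(\sqrt{\kappa k/R})$.
\end{theorem}

\begin{proof}
By the minimax theorem it suffices, for each graph $G$ whose edges have length at most $k$, to find one balanced set that cuts an $O(\sqrt{\kappa k/R})$ fraction of $G$. We accumulate sparse cuts as in \cite{LR99}.

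Start with $U=\emptyset$. While $\mu(U)<1/4$, let $\mu'$ be $\mu$ conditioned on $V\setminus U$. Balls of radius $R$ have $\mu'$-measure at most $2/3$, so $\E_{u,v\sim\mu'}\ed(u,v)\ge R/3$. Theorem \ref{th:round} gives a set $S$ of sparsity at most $\sigma=O(\sqrt{\kappa k/R})$ with respect to $\mu'$. After complementing it if necessary, $0<\mu'(S)\le1/2$. The fraction of $G$ that it cuts is at most $2\sigma\mu'(S)\le\frac83\sigma\mu(S\setminus U)$. Replace $U$ by $U\cup S$.

At the end $1/4\le\mu(U)\le5/8$. Every edge cut by $U$ is cut by one of the sets $S$, so $U$ cuts at most a $2\sigma$ fraction of $G$.
\end{proof}

\section{A Gap Instance}

\begin{theorem}\label{th:lower}
There is a constant $c>0$ such that, for all large $d$, some graph $G$ on binary strings of length at most $d$, with marginal $\mu$, has $\gamma(G)\ge c$ and
\[ \E_{u,v\sim\mu}\ed(u,v)\ \ge\ c\log d\E_{(u,v)\sim G}\ed(u,v)\ >\ 0 . \]
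In particular, $\kappa(d)=\Omega(\log d)$.
\end{theorem}

Our strings list the points of an orbit of a translation of a torus, so that translating only shifts the string. The translation removes the characters of low frequency, in the manner of the quotients in \cite{KN06}, and noise damps the others. Periodic encodings of phases also underlie the lower bound of \cite{Ope26}.

\medskip
\begin{proof}
Let $m$ be the largest integer with $m^22^{m/4+2}\le d$, so that $m=\Theta(\log d)$. Let $\Xi$ be the set of $\xi\in\Z^m$ with $\sum_j\sqrt{|\xi_j|}\le m/100$. Since $\int_0^\infty e^{-10\sqrt t}\,dt=1/50$,
\[ |\Xi|\le e^{m/10}\Big(\sum_{k\in\Z}e^{-10\sqrt{|k|}}\Big)^m\le e^{m/10}(1.04)^m\le2^{m/4}. \]
Choose a prime $p$ with $2^{m/4}<p\le2^{m/4+2}$. A nonzero $\xi\in\Xi$ has entries of size at most $m^2<p$, so it is nonzero modulo $p$. By a union bound there is $a\in\Z^m$ with $\langle\xi,a\rangle\not\equiv0\pmod p$ for all nonzero $\xi\in\Xi$.

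Let $Z=(Z_1,\ldots,Z_m)$ have independent symmetric $\frac12$-stable coordinates, scaled so that $\E e^{2\pi itZ_j}=e^{-\sqrt{|t|}/m}$. The standard tail bound $\P[|Z_j|>t]=O(1/(m\sqrt t))$ gives $\E\min\{|Z_j|,1\}=O(1/m)$. Take $\theta$ uniform in $(\R/\Z)^m$ and $\tau$ uniform in $\{0,\ldots,p-1\}$, all independent, and let
\[ \theta':=\theta+\tau a/p+Z . \]
The law of $(\theta,\theta')$ is symmetric. The eigenvalue of this step at the character $\xi\in\Z^m$ is $\exp(-\sum_j\sqrt{|\xi_j|}/m)$ if $p$ divides $\langle\xi,a\rangle$, and 0 otherwise. For $\xi\ne0$ it is therefore at most $e^{-1/100}$.

Define the {\em row} of $\theta$ to be the $m$-bit string $(\lfloor2\theta_j\rfloor)_j$, where $\theta_j\in[0,1)$. Let $x(\theta)$ be the concatenation of the rows of $\theta+ta/p$ for $t=0,\ldots,mp-1$. Its length is $n:=m^2p\le d$. Let $G$ be the law of $(x(\theta),x(\theta'))$. A function of $x(\theta)$ is a function of $\theta$, so $\gamma(G)\ge1-e^{-1/100}$.

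Edges are short on average. Adding $\tau a/p$ rotates the string by fewer than $pm$ symbols, which costs at most $2n/m$ edits. Adding $Z$ changes each bit with probability at most $2\,\E\min\{|Z_j|,1\}$. Thus $\E_{(u,v)\sim G}\ed(u,v)=O(n/m)$.

Independent strings are far apart. Fix a vertex $y$. It has period $pm$, so it has at most $pm(2m+1)$ distinct substrings of length at most $2m$. Choose a small absolute constant $c_0\in(0,1)$. Counting the deleted positions and the inserted positions and bits shows that at most $2^{m/4}$ strings of length $m$ are within distance $c_0m$ of any one of these substrings. For large $m$, then, at most a quarter of all $m$-bit strings are within $c_0m$ of a substring of $y$.

Every row of $x\sim\mu$ is uniformly distributed. By Markov's inequality, with probability at least $1/2$, at least half of the rows of $x$ are at distance more than $c_0m$ from all substrings of $y$. An optimal alignment of $x$ with $y$ divides $y$ into one substring per row, and its cost is the sum of the costs of the rows. In this event $\ed(x,y)\ge c_0n/2$. Hence $\E_{u,v\sim\mu}\ed(u,v)\ge c_0n/4$. The average edge length is positive because the gap is.
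\end{proof}

In this instance the strings have cost $\epsilon=O(1/\log d)$, while every cut has sparsity at least $\gamma(G)=\Omega(1)$. So in neither part of Theorem \ref{th:round} can $\kappa$ be replaced by $o(\log d)$.

\end{document}
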